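# KPZ fixed point asymptotics for ASEP with a general update schedule

Claude

*Autonomous unpublished manuscript*

**Abstract.** We replace the Poisson clocks of the asymmetric simple exclusion process (ASEP) by a general update schedule that is periodic in law, of finite range, and close to the Poisson one. This covers periodic jump rates, dynamic random environments and simultaneous jumps of several particles. In general these processes have no variational formula, and neither exact formulas nor stationary measures are known for them. We show that for every asymmetry and every sufficiently small *fixed* perturbation, the height function converges from general initial data to the KPZ fixed point. In particular, half-flat data lead to the Airy$_{2\to1}$ marginals. The proof shows that the directed landscape, up to four scaling parameters, attracts nearby models under rescaling.

## 1. Introduction and main results

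### 1.1. Preface

In ASEP, particles on $\mathbb Z$ attempt jumps to the left at rate $q>1/2$ and to the right at rate $p=1-q$. Jumps to occupied sites are cancelled. The height function fluctuates on the scale $t^{1/3}$, with a limit law that depends on the initial data.

For half-flat data, Ortmann, Quastel and Remenik [OQR] predicted the Airy$_{2\to1}$ process of [BFS]. Dimitrov and Murthy [DM] proved the one-point version for small $p/q$. Aggarwal, Corwin and Hegde [ACH1, ACH2] later treated all $q$ and general data. They obtained the KPZ fixed point [MQR] and the directed landscape [DOV] as limits.

These laws matter because they are conjectured not to depend on the microscopic rules, but the proofs above rest on integrability. The comparison method of Quastel and Sarkar [QS] applies to exclusion processes that share their Bernoulli stationary measures with TASEP. Dauvergne and Zhang [DZ] obtain the landscape for non-integrable processes in a TASEP-perturbative limiting regime. Universality results for last passage percolation and polymers [BM, KQ, R] need a parameter that degenerates with the system size. None of these applies if the rates of ASEP merely alternate between two nearby values.

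In this paper we prove universality for such processes at fixed parameters, using no information about their stationary measures.

### 1.2. ASEP with a general update schedule

**Definition 1.1.** Fix $m\in\mathbb N$, $\pi_0\in(1/2,1)$ and $A_0<\infty$. A *schedule* assigns to each *cell* $(k,n)\in\mathbb Z\times\mathbb Z_{\ge0}$ a finite random list of updates $(x,t,\pi)$ with
$$|x-km|\le 2m,\qquad t\in[n,n+1),\qquad \pi\in[\pi_0,1].$$
The lists are i.i.d. up to translation by $(km,n)$, and their length $N$ satisfies $\mathbb Ee^N\le A_0$.

Given the lists, each update independently becomes an attempted jump from $x+1$ to $x$ with probability $\pi$, and from $x$ to $x+1$ otherwise. Simultaneous attempts are executed in the order of $k$, and then in list order.

The schedule is *$\varepsilon_0$-close to* ASEP$(q)$ if the list of attempts of one cell is within total variation distance $\varepsilon_0$ of the list produced by Poisson clocks of rates $q$ and $p$ on the bonds $(x,x+1)$, $km\le x<km+m$.

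The height function satisfies $H(t,x)-H(t,x-1)=1-2\eta_t(x)$, where $\eta_t$ is the occupation variable. It is the negative of the height in [DM]. The two kinds of attempts at $x$ act by
$$H(x)\mapsto\max H(x\pm1)-1,\qquad H(x)\mapsto \min H(x\pm1)+1 .$$
For small $\varepsilon_0$, a positive density of sites receives no update during each unit of time. Hence the process is well defined, and influence travels farther than $Ct$ in time $t$ with probability at most $e^{-ct}$.

### 1.3. The limiting objects

Let $\mathcal L(x,s;y,t)$ be the directed landscape. The KPZ fixed point started from $\mathfrak h$ has, at time one, the law of $y\mapsto\sup_x[\mathfrak h(x)+\mathcal L(x,0;y,1)]$ [NQR]. If $\mathfrak h$ equals $0$ on $[0,\infty)$ and $-\infty$ elsewhere, its value at $y$ is distributed as $\mathcal A_{2\to1}(y)-y^2\mathbf 1\{y\le0\}$ [QR1].

### 1.4. Main result

**Theorem 1.2.** *Fix $q\in(1/2,1]$ and $m,\pi_0,A_0$. There is $\varepsilon_0>0$ such that every schedule that is $\varepsilon_0$-close to* ASEP$(q)$ *has constants $\mu,v\in\mathbb R$ and $a,b>0$ with the following property.*

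*Let $H^T(0,\cdot)$ be deterministic initial heights, and put $\mathfrak h^T(x)=H^T(0,\lfloor bT^{2/3}x\rfloor)/(aT^{1/3})$. Suppose that $\mathfrak h^T(x)\le C(1+|x|)$, and that $\mathfrak h^T\to\mathfrak h\not\equiv-\infty$ in the local Hausdorff topology of hypographs. Then, as $T\to\infty$,*
$$\frac{H^T(T,\lfloor vT+bT^{2/3}y\rfloor)-\mu T}{aT^{1/3}}\Longrightarrow\sup_x\big[\mathfrak h(x)+\mathcal L(x,0;y,1)\big]$$
*in the sense of finite-dimensional distributions in $y$.*

**Corollary 1.3.** *For the half-flat initial condition $\eta_0=\mathbf 1\{x\in2\mathbb N\}$, the limit at $y$ is distributed as $\mathcal A_{2\to1}(y)-y^2\mathbf 1\{y\le 0\}$. Step and flat data give the GUE and GOE Tracy–Widom laws.*

**Remark 1.4.** The theorem applies to each of the following:

- rates that are periodic in space and time and close to $(q,p)$;
- random rates that are independent over cells and close to $(q,p)$;
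- the translation-invariant Markov process in which, besides the ASEP moves, a prescribed finite sequence of left jumps is attempted at a small rate.

The result is perturbative and $\varepsilon_0$ is not explicit. We only treat density $1/2$, and we do not treat general configuration-dependent rates.

**Remark 1.5.** We show that if the process is close to $\mathcal L$ at all scales up to $T$, then after retuning $(\mu,v,a,b)$ it is closer at scale $2T$. The main new ingredient is a classification of the local first-order perturbations of $\mathcal L$. Several other ingredients are borrowed:

- improving an estimate by compactness and classification is the scheme of Avellaneda and Lin [AL];
- time slabs of a landscape were exchanged in Lindeberg's manner in [DZ];
- the argument with labels in Lemma 2.2 is due to Balázs and Seppäläinen [BS], and related couplings appear in [QS, ACH2];
- tail bounds are bootstrapped across scales in [GH];
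- comparison with stationary profiles follows [CP];
- Section 5 uses a form of the Brownian Gibbs property of [CH].

**Outline.** Section 2 compares the process with a finite-range max-plus model. Section 3 states two key propositions and deduces Theorem 1.2. The propositions are proved in Sections 4 and 5. Section 6 proves three facts about $\mathcal L$.

## 2. Prelimit estimates

In this section we fix notation and prove the estimates that use the particle system.

### 2.1. Definitions and notation

A *kernel* is a random function $Y:\mathbb R^2\to[-\infty,\infty)$. We write $(f\diamond Y)(y)=\sup_x[f(x)+Y(x,y)]$, and define $Y\diamond k$ and $Y\diamond Y'$ likewise. Set
$$\langle h,Y,k\rangle=\sup_{x,y}[h(x)+Y(x,y)+k(y)],\qquad F_Y(h,k)(c)=\mathbb P(\langle h,Y,k\rangle\le c).$$
We call $c$ the *level*.

For $S\ge1$, let $\mathcal C_S$ consist of the functions $f$ with $\sup f\ge -S$ and $f(x)\le S-|x|/S$. This set is compact in the hypograph topology. A pair $(h,k)$ has *size* at most $S$ if it lies in $\mathcal C_S^2$ after a translation and a change to $(h+z,k-z)$. With $\|g\|_1=\int_0^1|g(c)|dc$, put
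$$\|Y-Y'\|=\sup_{S\ge1}S^{-300}\sup_{h,k\in\mathcal C_S}\|F_Y(h,k)-F_{Y'}(h,k)\|_1. \tag{2.1}$$
With $I,J$ ranging over unit intervals, put
$$U_{\kappa,\lambda}(Y)=\sup_{I,J}e^{\kappa\lambda\,\mathrm{dist}(I,J)}\,\mathbb Ee^{\kappa\sup_{I\times J}Y},\qquad V_{\kappa,\lambda}(Y)=\sup_{|x-y|\le\lambda}\mathbb Ee^{-\kappa Y(x,y)},$$
and abbreviate $Z_\kappa=U_{\kappa,3}+V_{\kappa,1}$.

For a field $X(x,s;y,t)$, write $X_t=X(\cdot,0;\cdot,t)$. Working in *$t$-units* means measuring time in units of $t$, lengths in units of $t^{2/3}$ and heights in units of $t^{1/3}$. We write $X^{(t)}$ for $X_t$ in $t$-units. A number is *dyadic* if it equals $2^{-j}$ for some $j\ge0$.

For $\varphi\in\mathbb R^4$ define
$$(\varphi X)(x,s;y,t)=e^{-\varphi_3}\big[X(e^{\varphi_4}x+\varphi_2s,s;e^{\varphi_4}y+\varphi_2t,t)-\varphi_1(t-s)\big].$$
These maps form a group. For small $\varphi$ we have $\|\varphi X_1-\varphi X_1'\|\le C\|X_1-X_1'\|$.

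**Definition 2.1.** A *discrete model* with dyadic step $t_0$ and range $r_0$ is the $\diamond$-composition of i.i.d. one-step kernels of duration $t_0$ with three properties:

- A one-step kernel equals $-\infty$ when $|x-y|>r_0$.
- It is built from independent variables attached to points of $\mathbb R$, and its value at $(x,y)$ uses only those within distance $r_0$ of both $x$ and $y$.
- Its law is invariant under translations by $\zeta\mathbb Z$, for some $\zeta\le t_0^{2/3}$.

A *model* is either a discrete model or $\varphi\mathcal L$ with $\varphi$ small. In the second case $r_0=0$ and $t_0$ may be chosen arbitrarily small. The class of models is closed under time reversal.

Let $\Phi_{s,t}$ be the random evolution of heights. It is monotone and commutes with adding constants. With $\Lambda_x(y)=-|y-x|$, set $M(x,s;y,t)=\Phi_{s,t}\Lambda_x(y)$. This field is superadditive and satisfies $M\le-|x-y|$. It is $1$-Lipschitz in $x$ and $y$, so we round lattice positions without comment.

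For $\theta=(\mu,v,a,b)$ let
$$M^{\theta,T}(x,s;y,t)=\frac{M(bT^{2/3}x+vTs,\,Ts;\,bT^{2/3}y+vTt,\,Tt)-\mu T(t-s)}{aT^{1/3}} .$$
The parameter $\theta$ will stay in a fixed compact set on which $a,b>0$. There $M^{\theta',T}=\varphi M^{\theta,T}$, where, for nearby parameters, $|\varphi|$ is comparable to
$$d_T(\theta,\theta')=T^{2/3}|\mu-\mu'|+T^{1/3}|v-v'|+|a-a'|+|b-b'|.$$

We use the following facts about $\mathcal L$. All Brownian motions below have variance rate $2$ unless stated otherwise.

**(L1)** [DOV] The landscape has continuous geodesics and independent time increments. Its law is invariant under translations, time reversal and passage to $t$-units. The shear $\mathcal L(x+ws,s;y+wt,t)$ has the law of $\mathcal L-2w(y-x)-w^2(t-s)$. The field $\mathcal L_1(x,y)+(x-y)^2$ is stationary with marginal distribution $F_{\rm GUE}$. On a unit square, its supremum norm and its Hölder norms of order less than $1/2$ have tails at most $Ce^{-cu^{3/2}}$.

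**(L2)** [BSS] Let $B_1,B_2$ be independent two-sided Brownian motions with drifts $-A$ and $A$. Put $R_1=B_1$ and $R_2(x)=B_1(x)+\sup_{y\le x}(B_2-B_1)(y)$. Then $R_2$ has the increments of a Brownian motion with drift $A$. The joint law of the increments of $(R_1,R_2)$ is preserved by $f\mapsto f\diamond\mathcal L_t$.

**(L3)** [CHH] On a compact interval, the increments of $\mathcal L_1(0,\cdot)$ have a density with respect to Brownian motion that lies in $L^r$ for every $r<\infty$.

**(L4)** [QR2] If $h$ and $k$ are finite at only finitely many points, then $F_{\mathcal L_t}(h,k)(c)$ is smooth in $t>0$ and $c$.

### 2.2. Three lemmas

**Lemma 2.2.** *For every height function $H$, site $y$ and $T\ge2$, the difference*
$$\Phi_{0,T}H(y)-\max_x[H(x)+M(x,0;y,T)]$$
*is nonnegative, and it exceeds $u$ with probability at most $CTe^{-cu/\log T}$.*

**Lemma 2.3.** *Let $Y_t$ denote either $X^{(t)}$ for a model $X$, or $M_1^{\theta,tT}$ with $tT$ large. Given $\kappa,\kappa',\lambda$, there is a power of two $K$ such that every $B$ admits $B',\delta_1>0$ with the following properties.*

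1. *If $Z_\kappa(Y_{t/K})\le B$, then $Z_\kappa\le B'$ at the intermediate dyadic scales, and $(U_{2\kappa',2\lambda}+V_{2\kappa',2\lambda})(Y_t)\le B'$.*
2. *If in addition $\|Y_t-\mathcal L_1\|\le\delta_1$, then $U_{\kappa',\lambda}(Y_t)\le2U_{\kappa',\lambda}(\mathcal L_1)$, and the same holds for $V$.*

**Lemma 2.4.** *Let $T$ be a large power of two. Suppose that $Z_\kappa(M_1^{\theta,T'})\le B$ for all powers of two $T'\in[T^{1/10},T/2]$. Then there is a discrete model $X$ with $T^{-1/10}/2\le t_0\le T^{-1/10}$ and $r_0\le T^{-1/50}$ such that $Z_\kappa(X^{(t_0)})\le CB$ and*
$$\|X^{(t)}-M_1^{\theta,tT}\|\le T^{-1/6}\quad\text{for all dyadic }t\ge t_0 .$$

### 2.3. Proof of the lemmas from Section 2.2

*Proof of Lemma 2.2.* Nonnegativity follows from monotonicity.

Let $f_1,f_2$ be heights of the same parity such that $f_2-f_1$ is nondecreasing, with finitely many jumps. The dynamics preserves this property. Label the jumps from left to right.

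Let $f$ be the evolution of $f_1\vee f_2$. At the $i$-th jump $f-f_1$ increases by $2b_i$, with $b_i\in\{0,1\}$, and elsewhere it is constant. Initially $b=0\cdots01\cdots1$. The excess of $f$ over the maximum of the evolved $f_1,f_2$ is twice the excess of a partial sum of $b$ over its initial value.

The bits change only at an update between two adjacent jumps. Such an update sorts the two bits with probability $\pi$, puts them in the opposite order otherwise, and does not affect $f_1$ or $f_2$. So, given the lists and the trajectories of $f_1,f_2$, the bits follow a monotone dynamics with a deterministic schedule.

This dynamics is dominated by the one with all $\pi=\pi_0$, started from its stationary law. That law gives weight $((1-\pi_0)/\pi_0)^{j}$ to a configuration with $j$ inversions. Hence the excess has exponential tails, uniformly in $f_1,f_2$.

For an interval $A$, let $H_A=\max_{x\in A}[H(x)+\Lambda_x]$. If $A'$ is adjacent to $A$ on the right, the previous paragraphs apply to $(H_A,H_{A'})$. Up to probability $e^{-cT}$, we may replace $H$ by $H_A$ with $A=[y-CT,y+CT]$. Bisecting $A$ repeatedly gives $O(\log T)$ levels and $O(T)$ pairs, which proves the bound for $u\le CT$. For larger $u$, note that the difference is at most four times the number of updates at $y$. ∎

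*Proof of Lemma 2.3.* For a model, $Y_t$ is the composition of two independent copies of $Y_{t/2}$, rescaled. Sum over the intermediate unit interval and use $1.2<2^{1/3}$. This gives
$$U_{1.2\kappa,1.2\lambda}(Y_t)\le C(1+U_{\kappa,\lambda}(Y_{t/2}))^2 .$$
Passing through the midpoint gives the same bound for $V$.

For $M$, the composition is a lower bound. It is also an upper bound up to the error in Lemma 2.2. In normalized units, the supremum of that error over $I\times J$ has bounded exponential moments of every fixed order, so Hölder's inequality absorbs it. Iteration proves (1).

The bound in (1) gives uniform integrability, and it also settles all distant pairs $I,J$. The remaining variables $\sup_{I\times J}Y_t$ and $Y_t(x,y)$ have the form $\langle h,Y_t,k\rangle$ with data of bounded size. Their laws are therefore close to those for $\mathcal L_1$ when $\delta_1$ is small. This proves (2). ∎

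*Proof of Lemma 2.4.* Write $M$ for $M^{\theta,T}$. Choose $t_0$ as stated and put $W=t_0^{1/4}$. We may assume that $vTt_0$ is a multiple of $m$, since this moves lattice positions by $O(1/t_0)$.

Partition $\mathbb R$ into intervals $A$ of equal length $\zeta\in[t_0^{2/3}/2,t_0^{2/3}]$, each spanning a multiple of $m$ sites. For each time step and each $A$, independently resample all cells at normalized distance more than $W$ from $A$. For $x\in A$, let $\tilde M(x,y)$ be the resulting kernel.

Let the one-step kernel of $X$ be $\tilde M(x,y)$ if $|x-y|\le W/4$, and $-\infty$ otherwise. This is a discrete model with $r_0=3W$. It inherits the moment bound at scale $t_0$.

Put $\varepsilon=10^{-3}$. The following bounds hold outside an event of probability smaller than every power of $1/T$. For $0\le s<s'\le1$, $|x|\le T$ and $\bar t=\max(s'-s,t_0)$,
$$M(x,s;y,s')\le \bar t^{1/3}T^\varepsilon-\bar t^{-1/3}|x-y|,\qquad M(x,s;x,s')\ge-\bar t^{1/3}T^\varepsilon. \tag{2.2}$$
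To see this, expand the duration in binary. Use the hypothesis and Lemma 2.2 for pieces longer than $T^{1/10}$, and count updates in the remainder. The same bounds hold for each resampled system.

Fix a time step and $x\in A$. Let $f$ be the true evolution of the wedge at $x$. Let $\tilde f$ be the resampled evolution of the maximum of three wedges: that one, and two of normalized height $2$ at $x\pm W/2$.

By (2.2), $f<\tilde f$ near the lines $x\pm W/2$ throughout the step. The two systems receive the same attempts between these lines, so $f\le\tilde f$ there. By Lemma 2.2 and (2.2), the two extra wedges contribute less than $-\Theta$ at points with $|y-x|\le W/4$, where $\Theta=T^{1/130}$.

Exchanging the roles of the two systems shows that the one-step kernels of $M$ and $X$, truncated below at $-\Theta$, differ by at most $T^{-1/3+\varepsilon}$.

Now take data of size at most $T^\varepsilon$ in $t$-units. Consider a path that uses a step of weight less than $-\Theta$. The stretches between such steps have weight at most $2T^\varepsilon$ each, by (2.2) and superadditivity. So the path has a very negative score. Points with $|x|>T$ are irrelevant by the decay of the data.

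Thus, at levels in $[0,1]$, the values for $X$ and $M$ differ by at most $CT^{-1/3+\varepsilon}/t_0$ in $t$-units. Here we used Lemma 2.2 once per step. Larger sizes contribute at most $T^{-300\varepsilon}$ to (2.1). ∎

## 3. Weak convergence

In this section we state two key propositions and use them to prove Theorem 1.2.

### 3.1. Two key propositions

Put $\omega=10^{-3}$, and fix $\kappa$ and $B$. A model $X$ satisfies $\mathbf H(\delta)$ if $\max(t_0,r_0)\le\delta^4$ and
$$Z_\kappa(X^{(t)})\le B,\qquad\|X^{(t)}-\mathcal L_1\|\le\delta t^{-\omega}\qquad\text{for all dyadic }t\in[t_0,1].$$
We write $D_t=F_{X_t}-F_{\mathcal L_t}$. For a function $E$ of $(h,k)$, put
$$(P_uEP_{u'})(h,k)=\mathbb E\,E(h\diamond\mathcal L_u,\mathcal L'_{u'}\diamond k),$$
where $\mathcal L$ and $\mathcal L'$ are independent landscapes.

Given $(h,k)\in\mathcal C_S^2$, define the $2$-Lipschitz function
$$\Xi(z)=\sup_{x,y}\big[h(x)+k(y)-|x-z|-|y-z|\big].$$
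A *cluster* at depth $G$ is a component of $\{\Xi>-G\}$ on which $\Xi$ somewhere exceeds $-G/2$. A *splitting* is a family of restrictions $(h_i,k_i)\in\mathcal C_S^2$ of $(h,k)$ to at most $S$ disjoint open intervals that cover all clusters. Restricted functions equal $-\infty$ outside their interval.

**Definition 3.1.** A *defect* is a family $E_t$, indexed by dyadic $t$, of continuous maps from each $\mathcal C_S^2$ to $L^1_{\rm loc}(\mathbb R)$. The maps are translation invariant and satisfy $E_t(h+z,k+z')(c+z+z')=E_t(h,k)(c)$. In addition, for some $C,c>0$:

- **(D1)** In $t$-units, $\|E_t(h,k)\|_1\le Ct^{-\omega}S^{300}$ on $\mathcal C_S^2$.
- **(D2)** For dyadic $s\le t$, $\;E_t=\sum_{j=0}^{t/s-1}P_{js}E_sP_{t-(j+1)s}$.
- **(D3)** In $t$-units, the following hold up to an error $Ct^{-\omega}S^Ce^{-cG}$ in $\|\cdot\|_1$. If $\sup(h+k)\ge G$, then $E_t(h,k)=0$. For every splitting at depth $G$,
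$$E_t(h,k)=\sum_iE_t(h_i,k_i)\prod_{j\ne i}F_{\mathcal L_t}(h_j,k_j).$$
- **(D4)** $E_rP_{1-r}$ and $P_{1-r}E_r$ tend to zero in $\|\cdot\|_1$ as $r\to0$, for every $(h,k)$.

Defects form a vector space.

**Proposition 3.2.** *Suppose that $X_n$ satisfies $\mathbf H(\delta_n)$ and $\delta_n\to0$. Then there is a defect $E$ such that, along a subsequence, $D^n_1/\delta_n\to E_1$ in the weighted norm (2.1).*

**Proposition 3.3.** *The space $\{E_1: E\text{ is a defect}\}$ has dimension at most four.*

We also use the bound
$$\|X_1-\mathcal L_1\|\le C\|X^{(1/2)}-\mathcal L_1\|, \tag{3.1}$$
which follows from (4.1) and (4.4) below. Its constant depends only on $\kappa$ and $B$.

### 3.2. Improving the approximation

**Lemma 3.4.** (a) *For small $\varphi$, $\|\varphi\mathcal L_1-\mathcal L_1\|\le C|\varphi|$.*

(b) *There is $C_1=C_1(\kappa,B)$ such that the following holds for every $\eta>0$ and all sufficiently small $\delta$. If $X$ satisfies $\mathbf H(\delta)$, then some $\varphi$ satisfies*
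$$|\varphi|\le C_1\|X^{(1/2)}-\mathcal L_1\|,\qquad\|\varphi X_1-\mathcal L_1\|\le\eta\delta .$$

*Proof.* (a) Let $n(r)=\sup_{|\varphi|\le r}\|\varphi\mathcal L_1-\mathcal L_1\|$. This tends to zero as $r\to0$, by compactness of $\mathcal C_S$. Suppose that $n(r_j)/r_j\to\infty$ along some sequence $r_j\to0$, and choose $\varphi_j$ nearly attaining the supremum.

By scaling, $\varphi_j\mathcal L$ satisfies $\mathbf H(n(r_j))$. Proposition 3.2 then gives a defect with $E_1\neq0$.

By (L1), $\varphi\mathcal L_1$ has the law of a multiple of $\mathcal L_t$ plus affine terms, where $t=1+O(|\varphi|)$. So by (L4), $\|F_{\varphi\mathcal L_1}(h,k)-F_{\mathcal L_1}(h,k)\|_1=O(|\varphi|)$ for finitely supported $h,k$. Hence $E_1$ vanishes on a dense set, a contradiction.

(b) We have
$$\mathbb P(\varphi\mathcal L_1(0,y)\le c)=F_{\rm GUE}\big(e^{\varphi_3}c+\varphi_1+(e^{\varphi_4}y+\varphi_2)^2\big).$$
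Its four partial derivatives at $\varphi=0$ are linearly independent functions of $(c,y)\in[0,1]\times\{-1,0,1\}$. Let $\Sigma(Y)\in\mathbb R^4$ collect the integrals of $\mathbb P(Y(0,y)\le c)$ against these four functions. Then $\varphi\mapsto\Sigma(\varphi\mathcal L_1)$ is a diffeomorphism near $0$. We define $\Sigma(E_1)$ by the same linear formula.

By (a) and Proposition 3.2, difference quotients in the four coordinate directions have subsequential limits that are defects. Their $\Sigma$-values span $\mathbb R^4$. By Proposition 3.3, $\Sigma$ is therefore injective on $\{E_1\}$.

Now let $X_n$ satisfy $\mathbf H(\delta_n)$ with $\delta_n\to0$. Choose $\psi_n$ with $\Sigma(\psi_n\mathcal L_1)=\Sigma(X_{n,1})$. By (3.1), $|\psi_n|\le C\|X_n^{(1/2)}-\mathcal L_1\|$.

Both $X_n$ and $\psi_n\mathcal L$ satisfy $\mathbf H(C\delta_n)$. Divide their differences from $\mathcal L$ by $\delta_n$. Along any subsequence on which both converge, the two limiting defects have the same $\Sigma$-value, so they agree at $t=1$. Thus $\|X_{n,1}-\psi_n\mathcal L_1\|=o(\delta_n)$. Take $\varphi=\psi_n^{-1}$. ∎

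### 3.3. Proof of Theorem 1.2

The proof has three steps.

**Step 1.** We first consider ASEP$(q)$. Put $\gamma=q-p$ and $\theta_*=(-\gamma/2,\,0,\,(\gamma/2)^{1/3},\,2(\gamma/2)^{2/3})$.

By [ACG, Appendix B], the variable $M_1^{\theta_*,T}(0,y)+y^2$ has exponential tails, uniformly in large $T$ and in lattice velocities at most $0.9\gamma$.

Let $I,J$ be at distance $d$, with lattice velocity at most $0.8\gamma$. Prolong the segment joining them by a unit of time at each end. The added slabs are independent of the middle one. With probability at least $1/4$, they connect to its optimal pair in $I\times J$ with total weight at least $-2d^2-C(1+d)$. By superadditivity, $\sup_{I\times J}M_1^{\theta_*,T}+d^2-C(1+d)$ has an exponential upper tail. For larger velocities we use $M\le-|x-y|$.

So there are $\kappa$ and $B_0$ such that $U_{2\kappa,4}+V_{2\kappa,2}\le B_0/2$, both for $\mathcal L_1$ and for $M_1^{\theta_*,T}$ with $T$ large. By [ACH1], $M_1^{\theta_*,T}\Rightarrow\mathcal L_1$ uniformly on compact sets. With the moment bound and compactness of $\mathcal C_S$, this gives $\|M_1^{\theta_*,T}-\mathcal L_1\|\to0$.

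**Step 2.** Let $\delta_*$ be small and then $J_1$ large. Put $T_j=2^j$ and $\delta_j=\delta_*\min(1,2^{-\omega(j-J_1)})$. We construct parameters $\theta_j$ for $j\ge J_1/10$, equal to $\theta_*$ for $j\le J_1$, such that
$$\|M_1^{\theta_j,T_j}-\mathcal L_1\|\le\delta_j,\qquad(U_{2\kappa,4}+V_{2\kappa,2})(M_1^{\theta_j,T_j})\le B_0,\qquad d_{T_j}(\theta_{j-1},\theta_j)\le C_2\delta_j . \tag{3.2}$$

For $j\le J_1$, this follows from Step 1 if $\varepsilon_0$ is small. Indeed, the attempts in a finite box can be coupled with those of ASEP$(q)$. Far points and uniform integrability are controlled by $-|x-y|-2N_y\le M\le-|x-y|$, where $N_y$ counts the updates at $y$.

Assume (3.2) up to $J\ge J_1$, and put $T=T_{J+1}$. Summing the last bound in (3.2) gives $d_{T_j}(\theta_j,\theta_J)\le C\delta_j$. By Lemma 3.4(a), for $j\le J$,
$$\|M_1^{\theta_J,T_j}-\mathcal L_1\|\le C_3\delta_j,\qquad Z_\kappa(M_1^{\theta_J,T_j})\le CB_0 .$$

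Let $X$ be the model of Lemma 2.4 for $\theta_J$. Since $J_1$ is large, $\delta_J\ge T^{-\omega}$. So the error $T^{-1/6}$ is $o(\delta_J)$, and $\max(t_0,r_0)\le\delta_J^4$.

Apply Lemma 2.3 inductively over dyadic scales, starting from $t_0$. Since $\delta_*$ is small, it gives $Z_\kappa(X^{(t)})\le B$ for all $t\ge t_0$, with $B$ depending only on $\kappa$ and $B_0$. With (3.1), $X$ satisfies $\mathbf H(CC_3\delta_J)$.

Lemma 3.4(b), with $\eta$ small, now gives $\theta_{J+1}$ satisfying the first bound in (3.2). It also gives the third bound, because $\|X^{(1/2)}-\mathcal L_1\|\le2\delta_J$. The resulting $C_2$ depends only on $C_1$, and not on $C_3$. Lemma 2.3 gives the second bound. The constants are chosen in the order $B,C_1,C_2,C_3,\eta,\delta_*,J_1,\varepsilon_0$.

**Step 3.** By (3.2), $\theta_j$ converges to some $\theta$, and $d_{T_j}(\theta_j,\theta)\le C\delta_j$. Hence $\|M_1^{\theta,T_j}-\mathcal L_1\|\to0$. By Lemma 2.3, every $U_{\kappa,\lambda}$ and $V_{\kappa,\lambda}$ stays bounded.

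For general $T$, fix $n$ and write $T=NT_j+T'$ with $n\le N<2n$ and $0\le T'<T_j$. Using Lemma 2.2 and exchanging the $N$ slabs one at a time, we obtain convergence to $\mathcal L$ over the time $NT_j$, along subsequences on which $NT_j/T$ converges.

Expand $T'$ in binary and use the moment bounds. The remaining kernel is at most $o(1)-cn^{1/3}|x-y|$ on compact sets, and at least $-o(1)$ at any independent point of the diagonal. Here $o(1)\to0$ in probability as $n\to\infty$. Therefore
$$\langle h^T,M_1^{\theta,T},k\rangle\Longrightarrow\langle h,\mathcal L_1,k\rangle\quad\text{whenever }h^T\to h\text{ in }\mathcal C_S\text{ and }k\in\mathcal C_S .$$

Take $k$ finitely supported. The bound on $U_{\kappa,\lambda}$, with $\lambda$ large, lets us truncate $\mathfrak h^T$ to a large compact interval. Lemma 2.2 identifies the true height with $\mathfrak h^T\diamond M_1^{\theta,T}$ up to $o(1)$. This proves Theorem 1.2, and Corollary 1.3 follows from Section 1.3. ∎

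## 4. Asymptotic analysis: Part I

In this section we prove Proposition 3.2. Throughout, $X$ satisfies $\mathbf H(\delta)$ with $\delta$ small.

### 4.1. Preliminary estimates

A *hybrid* is a composition of independent pieces of $X$ and $\mathcal L$ on consecutive time intervals. We often omit the symbol $\diamond$ between such pieces. Telescoping gives
$$D_t(h,k)=\sum_{j=0}^{t/s-1}\mathbb E\,D_s\big(h\diamond X_{js},\ \mathcal L_{t-(j+1)s}\diamond k\big). \tag{4.1}$$

Let $Q\subset[0,1]$ be a dyadic interval, and let $X_Q$ be the kernel across it. Let $\xi_Q$ be the least nonnegative number such that, for all dyadic subintervals $Q'\subset Q$ and all $x,y$,
$$X_{Q'}(x,y)+|x-y|\le|Q'|^{1/6}\big(\xi_Q+C\log(2+|x|)\big).$$
A union bound gives
$$\mathbb P(\xi_Q>u)\le C\exp(-cu|Q|^{-1/6}),\qquad u\ge1. \tag{4.2}$$
The same bound holds for $\mathcal L$.

Suppose that $[0,1]$ is partitioned into dyadic intervals with $\xi_Q\le u$, at most two of each length. Then every portion of a path that runs from $x$ to $y$ inside $[-z,z]$ has
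$$\text{weight}\le-|x-y|+C(u+\log(2+z)). \tag{4.3}$$
With the bound on $V$, it follows that a hybrid of duration at most one maps $f\in\mathcal C_S$ into $\mathcal C_{S'}$, where
$$\mathbb P(S'>C(S+u))\le Ce^{-cu}. \tag{4.4}$$

The next lemma is proved in Section 6.

**Lemma 4.1.** (a) *Let $O_1,\dots,O_n$ be open sets at positive distances from one another. Then $\mathcal L$ can be coupled with independent landscapes $\mathcal L^{(i)}$, jointly with independent time increments, so that paths inside $O_i$ have the same length in $\mathcal L$ and in $\mathcal L^{(i)}$.*

(b) *If $h_n\to h$ in $\mathcal C_S$, then $h_n\diamond\mathcal L_r\to h\diamond\mathcal L_r$ in total variation on each compact interval.*

For discrete models, (a) holds by resampling, provided the distances exceed $2r_0$.

The following lemma gives locality with an error *proportional to $\delta$*.

**Lemma 4.2.** *Let $t\ge\delta^{1/2}$ be dyadic, and work in $t$-units with $(h,k)\in\mathcal C_S^2$. If $\sup(h+k)\ge G$, then*
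$$\|D_t(h,k)\|_1\le C\delta t^{-\omega}S^Ce^{-cG}.$$
*For any splitting at depth $G$, the same bound holds for*
$$D_t(h,k)-\Big(\prod_iF_{X_t}(h_i,k_i)-\prod_iF_{\mathcal L_t}(h_i,k_i)\Big).$$
*Moreover, $|F_{\mathcal L_t}(h,k)-\prod_iF_{\mathcal L_t}(h_i,k_i)|\le CS^Ce^{-cG}$ on $[0,1]$. These bounds also hold for a union of finitely many dyadic slabs, with constants depending on the slabs.*

Now let $\tau\ge\delta^{1/2}$ be small and dyadic. Put $\ell=\tau^{2/3}$ and $G=\tau^{-\varepsilon}$, where $\varepsilon>0$ is a small constant. No exponent $C$ in $G^C$ depends on $\varepsilon$. A quantity is *negligible* if it is smaller than every power of $\tau$. An event holds *with high probability* (w.h.p.) if its complement has negligible probability.

**Lemma 4.3.** *Let $h,k\in\mathcal C_S$ with $S\le\tau^{-1/95}$. Let $f$ be the evolution of $h$ by a hybrid that ends with a piece of $X$ or $\mathcal L$ of duration $1/4$. Then w.h.p. the following holds in $\tau$-units, for every $c$ with $\sup(f+k)\le c+G$.*

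*Every cluster of $(f-c,k)$ at depth $G$ has length at most $G^C$, and the restriction of the pair to it has size at most $G^C$. Each cluster lies within distance $7G$ of a point where $f+k\ge c-3G$.*

Apply Lemmas 4.2 and 4.3 on each interval of levels of length $\ell^{1/2}$, and apply $\mathbf H(\delta)$ to each cluster. On the exceptional event use $\mathbf H(\delta)$ and (4.4). In the original units we obtain
$$\mathbb E\|D_\tau(f,k)\|_1\le\delta\big(\tau^{-\omega}G^C\mathcal N+\text{negligible}\big), \tag{4.5}$$
where
$$\mathcal N=\sum_I\int_0^1\mathbb P\Big(\sup_I(f+k)\ge c-4G\ell^{1/2},\ \sup(f+k)\le c+2G\ell^{1/2}\Big)dc .$$
The sum is over grid intervals $I$ of length $\ell$ in $[-\tau^{-1/30},\tau^{-1/30}]$. Trivially, $\mathcal N\le\tau^{-1/2}$.

**Lemma 4.4.** *If $S$ is fixed and the hybrid consists of $\mathcal L$ alone, then $\mathcal N\le G^C\tau^{1/3}$ for small $\tau$.*

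By time reversal, these statements also hold with the roles of the two profiles exchanged.

### 4.2. Proof of Proposition 3.2

The proof has three steps.

**Step 1.** We show that for large $S$,
$$\|D_1(h,k)\|_1\le\delta S^{299}\quad\text{on }\mathcal C_S^2. \tag{4.6}$$
We may assume $\delta S^{299}\le1$. Take $\tau$ comparable to $S^{-100}$, so that $\tau^2\ge\delta$, and use (4.1) with $s=\tau$.

In each term, one of the two profiles has evolved for time at least $1/4$. By (4.4), (4.5) applies after conditioning on the other profile. The sum is at most $\delta\tau^{-1-\omega-1/2}G^C\le\delta\tau^{-2}$, which proves (4.6).

**Step 2.** We show that $D_1^n/\delta_n$ is asymptotically equicontinuous on $\mathcal C_S^2$. For small dyadic $r$, with differences understood in terms of $F$,
$$X_1-\mathcal L_1=(X-\mathcal L)_rX_{1-r}+\mathcal L_rX_{1-2r}(X-\mathcal L)_r+\mathcal L_r(X-\mathcal L)_{1-2r}\mathcal L_r .$$

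Apply (4.5) with $\tau=r$ to the first two terms. Each summand of $\mathcal N$ is a difference of two integrals of distribution functions $F$. So, for fixed $r$, $\mathcal N$ differs by $O(\delta_n)$ from its value for $\mathcal L$. By Lemma 4.4, the first two terms are at most $\delta_nr^{1/4}$ for large $n$, uniformly on $\mathcal C_S^2$.

The third term equals $\delta_nP_r\Delta_nP_r$. By (4.1), $\|\Delta_n(f,g)\|_1$ is bounded by a power of the size of $(f,g)$, uniformly in $n$.

By Lemma 4.2, restricting $(f,g)$ to $(-R,R)$ changes $\Delta_n$ by at most $C_rR^Ce^{-c\sqrt R}$ when $f,g\in\mathcal C_{R^{1/4}}$. Lemma 4.1(b) and (4.4) now show that $P_r\Delta_nP_r$ is equicontinuous. Letting $r\to0$ proves the claim.

**Step 3.** Equicontinuity under $h\mapsto h-c$ gives compactness in $L^1_{\rm loc}$ of the level variable. By Arzelà–Ascoli, $D^n_1/\delta_n$ converges along a subsequence, uniformly on each $\mathcal C_S^2$. By (4.6), it converges in the norm (2.1).

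After rescaling, the same argument applies to each fixed dyadic $t$. Let $E_t$ be the limits along a diagonal subsequence. They are translation invariant because $\zeta\to0$.

Property (D1) follows from $\mathbf H(\delta_n)$, and (D3) follows from Lemma 4.2. Property (D4) follows from the estimate of the end terms in Step 2.

The functions $F_{X_{n,u}}(h,\cdot)$ converge, so $h\diamond X_{n,u}\Rightarrow h\diamond\mathcal L_u$ in the hypograph topology. Dividing (4.1) by $\delta_n$ and using (4.4) gives (D2). ∎

### 4.3. Proof of the lemmas from Section 4.1

*Proof of Lemma 4.2.* Rescale so that $t=1$, and write $\delta$ for $\delta t^{-\omega}$. Then $r_0\le1$ and $t_0\le\delta$. We may assume $G\ge C\log(2S)$, since otherwise the bounds follow from $\mathbf H(\delta)$.

Couple $X$ and $\mathcal L$ with independent copies, one for each interval of the splitting. The $i$-th copy agrees with the original on paths that stay in the $i$-th interval, at distance more than $2$ from its ends.

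Let $T_A$ be the passage value of $(h,k)$. Let $T_B$ be the maximum over $i$ of the passage value of $(h_i,k_i)$ in the $i$-th copy. For the first assertion, set $T_B=+\infty$ instead.

Call $Q$ *tame* if $\xi_Q\le c_0G$ for $X$, $\mathcal L$ and all the copies. For the first assertion, require also that the vertical passage values across $Q$, at a fixed near-maximizer of $h+k$, be at least $-c_0G|Q|^{1/6}$. Then $Q$ fails to be tame with probability at most $CS\exp(-cG|Q|^{-1/6})$.

Suppose that $[0,1]$ is partitioned into tame intervals, at most two of each length. We claim that, for small $c_0$, the events $\{T_A\le c\}$ and $\{T_B\le c\}$ coincide for $c\in[0,1]$ in any hybrid on this partition.

For the first assertion both events fail. For the second, (4.3) and the decay of the data confine a path of nonnegative score to $|z|\le CS^2G$. A second use of (4.3) shows that $\Xi\ge-G/4$ along the path. So the path stays well inside one cluster. The same holds in the copies, which proves the claim. It also proves the bound for $F_{\mathcal L_t}$.

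Given $Q$, use $X$ before $Q$ and $\mathcal L$ after $Q$. Let $\Gamma_Q(c)$ be the change in $\mathbf 1\{T_A\le c\}-\mathbf 1\{T_B\le c\}$ when $\mathcal L$ is replaced by $X$ on $Q$, averaged over the noise in $Q$. We must bound $\Gamma_{[0,1]}$.

Each $\Gamma_Q$ is the conditional expectation of the sum of $\Gamma$ over the two halves of $Q$. Apply $\mathbf H(\delta)$ to the evolved data, factor by factor in the case of $T_B$. With (4.4), this gives
$$\big(\mathbb E\|\Gamma_Q\|_1^2\big)^{1/2}\le C\delta(S/|Q|)^C .$$

Expand $\Gamma_{[0,1]}$ into halves repeatedly. Stop at $Q$ if the other half of its parent is not tame; this event depends only on the noise outside $Q$. By Cauchy–Schwarz, the terms stopped at length $2^{-j}$ contribute at most $C\delta(2^jS)^C\exp(-cG2^{j/6})$.

At length $t_0$, the claim shows that a surviving term is bounded by twice the probability that $Q$ is not tame. These terms contribute at most $CSt_0^{-1}\exp(-cGt_0^{-1/6})\le C\delta Se^{-cG}$. Summing over $j$ gives the result. For a union of slabs, begin the expansion with (4.1). ∎

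*Proof of Lemma 4.3.* Write $X$ for the final piece of the hybrid, and put $\bar S=\tau^{-1/90}$. W.h.p. all profiles lie in $\mathcal C_{\bar S}$, so only points with $|z|\le\bar S^3$ matter. We write $A\prec A'$ if, for each $\varepsilon'>0$, we have $A\le\tau^{-\varepsilon'}A'$ w.h.p.

**Step 1.** Put $\eta=1/64$. We claim that for dyadic $t\ge\tau$ and $|x|,|y|\le\bar S^8$,
$$X_t(x,y)+(1-\eta)\frac{(x-y)^2}t\prec t^{1/3},\qquad-X_t(x,y)-(1+\eta)\frac{(x-y)^2}t\prec t^{1/3}. \tag{4.7}$$
The first bound is uniform in $x,y$, and the second is for fixed $x,y$.

Fix a large constant $A$. At all scales at least $\tau^4$, Lemma 2.3 and (L1) give $U_{1,j}\le Ce^{j^2/4}$ and $V_{1,j}\le Ce^{j^2}$ for integers $j\le5A$. Here $C$ does not depend on $A$. This settles the case $|x-y|\le2At^{2/3}$.

Otherwise, cut the slab into $n$ equal dyadic slabs, so that in their units the straight line has velocity $\lambda\in[A,2A]$. These slabs are longer than $\tau^4$, and $(x-y)^2/t$ becomes $n\lambda^2$.

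Use $U_{1,j}$ with $j=\lceil2\lambda\rceil+1$, and sum over the intermediate unit intervals. The exponential moment of the passage value is at most $e^{-n\lambda^2+Cn\lambda}$. Use $V_{1,\lceil\lambda\rceil}$ along the straight line. The exponential moment of the negative of the passage value is at most $e^{n\lambda^2+Cn\lambda}$. Markov's inequality and a union bound give (4.7), if $C/A\le\eta$.

**Step 2.** We show that, for each fixed $z$ with $|z|\le\bar S^3$, in $\tau$-units,
$$f(y)-f(z)\prec(1+|y-z|)^{3/4}\quad\text{for all }y. \tag{4.8}$$

In the original units, suppose that a profile $g$ satisfies $g(x)\le g(z)+\alpha+(x-z)^2/(4t)$ for all $x$. Put $g'=g\diamond X_t$ and $u=(x-z)^2/t$.

Apply the second bound in (4.7) from $z$, and from a near-maximizer of $g-(1+\eta)u$. Both points are independent of the slab. We obtain, with an error $e\prec t^{1/3}$,
$$g(x)-g'(z)\le e+\min(\alpha+u/4,\ (1+\eta)u).$$
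Now use the first bound in (4.7), together with $(x-y)^2\ge(1-\eta)(x-z)^2-(y-z)^2/\eta$. This yields
$$g'(y)\le g'(z)+4\eta\alpha+2e+(y-z)^2/(\eta t).$$
Points outside $[-\bar S^8,\bar S^8]$ are irrelevant by the decay of the profiles.

The new bound has the original form, with $t$ replaced by $t/256$ and $\alpha$ replaced by $\alpha/16+2e$. After a preliminary slab of length $1/8$ we may start with $\alpha=\bar S^7$.

Iterate over slabs of lengths $256^{-1},256^{-2},\dots$ that end at the final time. For each $t=256^{-j}\ge\tau$ this gives
$$f(y)-f(z)-(y-z)^2/(4t)\prec\bar S^7t^{1/2}+t^{1/3}.$$
Choosing $t$ comparable to $\max(\tau,|y-z|^{3/2})$ proves (4.8). For $|y-z|$ of order one or more, use the initial bound $\bar S^7$.

**Step 3.** Work in $\tau$-units. Apply (4.8) at a near-maximizer of $k$ in each unit interval.

If $\Xi(z)>c-G$ and $\sup(f+k)\le c+G$, it follows that $f+k\ge c-3G$ at some point within distance $7G$ of $z$. The same estimate bounds the size of a cluster by a power of $G$ and of its length. It remains to bound the length.

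Choose a final slab of dyadic duration whose height unit is between $10G$ and $20G$. Let $f_0$ be the profile at its start. It satisfies (4.8) in the units of this slab.

Take blocks $B_j$ of length $20G$, spaced $G^4$ apart. Put $V_j=\sup_{B_j}(f+k)$. If a cluster contains $n$ consecutive blocks, then the corresponding $V_j$ lie in an interval of length $4G$.

Pass to the units of the final slab. By (4.3) and (4.8), w.h.p. the optimal path for $V_j$ stays within distance $G^{1/2}$ of $B_j$. By Lemma 4.1(a), given $f_0$, we may replace the $V_j$ by independent passage values with data of size at most $G$.

For $\mathcal L$, let $v_j$ be the value obtained when the kernel is replaced by $-(x-y)^2$. By (L1), $V_j\le v_j+C(\log G)^{2/3}$ with probability at least $1/2$. The Tracy–Widom upper tail at a single near-optimal pair shows that $V_j$ exceeds this bound by $3$ with probability at least $G^{-C}$.

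The comparison with $X$ costs at most $\delta\tau^{-\omega}G^C$, which is much smaller than $G^{-C}$. So for $X$, too, $V_j$ avoids any given interval of length less than one with probability at least $G^{-C}/2$. Taking $n=G^{C+1}$ makes the probability of a long cluster negligible. ∎

*Proof of Lemma 4.4.* Put $g=CG\ell^{1/2}$. Call $I$ *near-maximal* if $\sup_I(f+k)\ge\sup(f+k)-g$. W.h.p. only intervals in $|x|\le G^3$ contribute to $\mathcal N$. It suffices to bound the expected number of near-maximal intervals by $G^C$ in each window of length $G^{-8}$.

Evolve the pair in (L2), with $A=G^4$, by the same landscape as $f$. Call the evolved pair $(R_1,R_2)$. W.h.p. the geodesics for $R_1$ and $R_2$ start to the left and to the right of those for $f$. By path crossing, the increments of $f$ in the window lie between those of $R_1$ and $R_2$.

Let $z$ be the left end of $I$. Then $f-f(z)$ is bounded below by $R_1-R_1(z)$ on the right of $z$, and by $R_2-R_2(z)$ on the left. By (L2), these are independent Brownian motions with drift.

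On the window, the Girsanov density that removes their drifts has bounded moments. So, up to a negligible error, the probability that $I$ is near-maximal is at most $Cp_I^{1-\varepsilon}$. Here $p_I$ is the probability that $\sup_I(B+k)$ is within $3g$ of the supremum over the window, for a Brownian motion $B$.

Add to $B$ a bump of height $4g$ on $I$, supported within distance $g^2$ of $I$. Its Cameron–Martin norm is bounded. Hence $p_I\le C\tilde p_I^{\,1-\varepsilon}$, where $\tilde p_I$ is the probability that all maximizers lie within distance $g^2$ of $I$.

Since $\sum_I\tilde p_I\le Cg^2/\ell$, Hölder's inequality completes the proof. ∎

## 5. Asymptotic analysis: Part II

In this section we prove Proposition 3.3. We pair defects with initial laws whose evolution is Brownian above an independent barrier.

### 5.1. Reduction to a single estimate

Let $\nu$ be the law of $x\mapsto c+B(x)-|x|$, where $B$ is a two-sided Brownian motion and $c$ has Lebesgue measure.

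A *test* consists of a dyadic $t$, times $u,u'\in(0,1]$, and two functions $\chi,\chi'$ of the form $\prod_{i=0}^N\mathbf 1\{h(x_i)\ge a_i\}$ with $x_0=0$. Put
$$\mathcal I(E)=\iint\chi(h)\chi'(k)\,(P_uE_tP_{u'})(h,k)(0)\,\nu(dh)\nu(dk).$$
The integral converges absolutely. Indeed, by (D1) and (D3), the contribution of $h(0)+k(0)>z$ decays faster than every power of $z$.

**Lemma 5.1.** *For each small dyadic $s$ there is a linear map $\mathbf m_s$ from defects to $\mathbb R^4$ with the following property. If $\mathbf m_s(E)=0$, then $|\mathcal I(E)|\le Cs^{1/4}$ for every test. The constant depends only on the test and on the constants in* (D1) *and* (D3).

*Proof of Proposition 3.3.* Given five defects, choose for each $s$ a combination with unit coefficient vector in the kernel of $\mathbf m_s$. Along a subsequence the coefficients converge. The limiting combination $E$ satisfies $\mathcal I(E)=0$ for all tests.

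The functions $\chi$ are closed under products and generate the Borel sets. So $P_uE_tP_{u'}$ vanishes almost everywhere. Every element of $\mathcal C_S$ can be approximated, within some $\mathcal C_{S'}$, by $\nu$-typical paths. By continuity, $P_uE_tP_{u'}$ vanishes identically.

Now (D2) gives $E_1=E_rP_{1-r}+P_{1-r}E_r$, and (D4) gives $E_1=0$. ∎

We need one more fact about $\mathcal L$, proved in Section 6.

**Lemma 5.2.** *Let $h\sim\nu$, $f=h\diamond\mathcal L_u$ and $f'=h\diamond\mathcal L_{u+s}$. Put $\Gamma(df')=e^{-f'(0)}\nu(df')$. Then, for $\Psi\ge0$,*
$$\int\nu(dh)\,\mathbb E\Psi(h,f,f')=C\int\Gamma(df')\,\mathbb E\big[e^{h^*(0)}\Psi(h^*,f^*,f')\big],$$
*where*
$$h^*(x)=\inf_y[f'(y)-\mathcal L(x,0;y,u+s)],\qquad f^*(x)=\inf_y[f'(y)-\mathcal L(x,u;y,u+s)].$$
*The constant $C$ is bounded for bounded $u+s$.*

On an interval $[y_-,y_+]$, the measure $\Gamma$ is Wiener measure with Lebesgue starting point, weighted by
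$$\exp\big(-\tfrac12f'(y_-)-\tfrac12f'(y_+)-\tfrac14(y_+-y_-)\big).$$
Outside the interval, the path continues as a Brownian motion that drifts downward at rate one.

### 5.2. Proof of Lemma 5.1

We use the notation of Section 4 with $\tau=s$, so $\ell=s^{2/3}$ and $G=s^{-\varepsilon}$. By (D2), it suffices to bound by $Cs^{5/4}$ the integral of a single term $P_{u_1}E_sP_{u_2}$ with $u_1\ge u$ and $u_2\ge u'$.

Put $f=h\diamond\mathcal L_{u_1}$, $f'=h\diamond\mathcal L_{u_1+s}$ and $g=\mathcal L'_{u_2}\diamond k$. The proof has five steps.

**Step 1. Localization.** The region $h(0)+k(0)>G$ contributes negligibly, and the remaining region has mass $O(G^2)$. There, w.h.p., all profiles have size at most $G^2$, so only points with $|x|\le G^5$ matter.

By (L1), w.h.p. the profiles $f,f',g$ are *regular* on this range. This means that in $s$-units their increments over a distance $d$ are at most $G^{1/10}(1+d)^{3/4}$.

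Use (D3), Lemma 4.3 with $X=\mathcal L$, and the factorization of $F_{\mathcal L_s}$ in Lemma 4.2. Up to a negligible error after integration,
$$E_s(f,g)(0)=\sum_JE_s(f|_J,g|_J)(0)\;\mathbb P\big(f'+g\le0\text{ off }J\,\big|\,f,g\big). \tag{5.1}$$
The sum is over clusters whose length and size are at most $G^C$ in $s$-units. If $\sup(f+g)\ge G\ell^{1/2}$, both sides are negligible.

Property (D3) uses one splitting for a whole interval of levels. So in (5.1) we take the clusters of $(f+\vartheta\ell^{1/2},g)$ and average over $\vartheta\in[0,1]$.

Let $\rho=\ell G^{C'}$ with $C'$ large, and put $W_x=[x-\rho,x+\rho]$ for $x\in\ell\mathbb Z$. Define $d_x^0(f,f',g)$ from the terms of (5.1) in which $J$ has its left end in $[x,x+\ell)$, with three changes:

- Replace the probability by $\mathbf 1\{f'+g\le0\text{ on }W_x\setminus J\}$.
- Compute the clusters from the restrictions of $f,g$ to the central quarter of $W_x$.
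- Multiply by the *cutoff*, the indicator that $f',g$ are regular on $W_x$ and $|f'+g|(x)\le G^C\ell^{1/2}$.

W.h.p. the last two changes have no effect. Thus our term equals, up to a negligible error,
$$\sum_{|x|\le G^5}\iint\chi\chi'\;\mathbb E\big[d_x^0\,\mathbf 1\{f'+g\le0\text{ off }W_x\}\big]\,d\nu\,d\nu . \tag{5.2}$$

**Step 2. Barriers.** Apply Lemma 5.2 to $f'$, and its time reverse to $g$.

The weight $e^{h^*(0)}\chi(h^*)$ is a mixture of indicators of the form $\chi(h^*)$, with $a_0$ replaced by some $a\ge a_0$. The mixing measure gives mass $e^z$ to $\{a\le z\}$. Each such indicator equals $\mathbf 1\{f'\ge\beta\}$, where
$$\beta=\max_i\beta^{(i)},\qquad\beta^{(i)}(y)=a_i+\mathcal L(x_i,0;y,u_1+s).$$
In the same way, $g$ acquires an independent barrier $\beta'$ with a mixing parameter $a'$.

The integrand of (5.2) vanishes unless $f'(0)+g(0)\le1$. So $a+a'\le1-\mathcal L(0,0;0,u_1+s)-\mathcal L'_{u_2}(0,0)$. Hence parameters larger than $\log G$ contribute negligibly. At the cost of a factor $G^2$, we may fix $a$ and $a'$.

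Both $f^*$ and $\beta$ use the landscape in the slab $[u_1,u_1+s]$. Apply Lemma 4.1(a) to this slab, with the sets $\{|y-x|<\rho/2\}$ and $\{|y-x|>3\rho/4\}$. Compute $f^*$ with the first copy, from $f'|_{W_x}$. Compute $\beta$ with the second copy.

By regularity and (4.3), w.h.p. this changes neither $f^*$ on the central quarter nor $\beta$ outside $W_x$. Inside $W_x$, both versions of $\beta$ oscillate by at most $G\sqrt\rho$.

Average $d_x^0$ over the first copy. We obtain a function $d_x(f',g)$ of the restrictions of $f',g$ to $W_x$. It is linear in $E$, and it does not depend on the test or the barriers. Up to translation, it does not depend on $x$.

**Step 3. Moments.** Put $w=(f'-g)/2$ and $\sigma=-(f'+g)$. Under Wiener measure these are independent Brownian motions with variance rates $1$ and $4$. The function $d_x$ depends on $w$ only through its increments. Put
$$w_0=w(x-\rho),\qquad\eta=w(x+\rho)-w_0,\qquad\sigma_\pm=\sigma(x\pm\rho).$$
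Let $[\,\cdot\,]$ denote the Wiener integral on $W_x$ with $w_0$ fixed and with Lebesgue starting point for $\sigma$. Integrating over the level and using (D1) gives
$$[\,|d_x|\,]\le\ell^{1/2}s^{-\omega}G^C. \tag{5.3}$$
Define
$$\mathbf m_s(E)=\big([\,d_x\,\sigma_-\sigma_+P\,]\big)_P,\qquad P\in\{1,\ \eta,\ \eta^2,\ \sigma_-^2+\sigma_+^2\}.$$
Assume that $\mathbf m_s(E)=0$.

We can also remove the moment with $P=\sigma_+^2-\sigma_-^2$. Let $\psi=\mathbf 1_{[0,\ell^{1/2}]}$ and
$$n_x=\big(\psi(\sigma(x+\ell))-\psi(\sigma(x))\big)\,\mathbf 1\{\sigma\ge0\text{ on }W_x\}.$$
The contribution of $n_x$ to (5.2) telescopes in $x$.

For the killed process, $\sigma(y)$ and $\sigma(y)^3-12y\sigma(y)$ are martingales. Consequently the four moments of $n_x$ vanish, while
$$[\,n_x\sigma_-\sigma_+(\sigma_+^2-\sigma_-^2)\,]=-24\ell\int\psi(z)z^2dz=-8\ell^{5/2}.$$
By (5.3) and the cutoff, the corresponding moment of $d_x$ is at most $\ell^{5/2}s^{-\omega}G^C$.

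Subtract from $d_x$ a suitable multiple of $n_x$, multiplied by the cutoff. This preserves (5.3) and changes (5.2) negligibly. All five moments are now negligible.

**Step 4. Taylor expansion.** Condition on the barriers. Let $Z_+(y;w,\sigma)$ be $e^{\sigma/2-(y-x)/2}$ times the probability that the downward-drifting paths, started at $y$ from the given values, satisfy
$$f'\ge\beta,\qquad g\ge\beta',\qquad f'+g\le0\qquad\text{on }[y,\infty).$$
Define $Z_-$ symmetrically. By the description of $\Gamma$, the $x$-th term of (5.2) is, up to the bounded constants of Lemma 5.2,
$$\mathbb E\int dw_0\,\Big[\,d_x\,\mathbf 1\{f'\ge\beta,\ g\ge\beta'\text{ on }W_x\}\,Z_-(x-\rho;w_0,\sigma_-)\,Z_+(x+\rho;w_0+\eta,\sigma_+)\Big].$$
The indicator here still involves the original version of $\beta$.

Choose $r_*=\ell G^C\ge\rho$ so that $|w-w_0|$ and $|\sigma|$ are at most $\sqrt{r_*}/2$ on the support of $d_x$, and so that $G\sqrt\rho\le\sqrt{r_*}/2$. Fix $r_1=G^{-C}$ with $C$ large.

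Let $r=r(w_0)$ be the largest dyadic number in $[r_*,r_1]$ such that
$$\beta\le w_0-3\sqrt r,\qquad\beta'\le-w_0-3\sqrt r\qquad\text{on }[x-2r,x+2r].$$
If there is no such number, put $r=r_*$. Let $M_\pm$ be the supremum of $Z_\pm$ on the box
$$|y-x|\le2r,\qquad|w-w_0|\le\sqrt r,\qquad0\le\sigma\le\sqrt r .$$

Suppose that such a number exists. Then the indicator equals one. On the box, $Z_\pm$ solves $\pm\partial_yZ+\frac12\partial_w^2Z+2\partial_\sigma^2Z=0$ and vanishes at $\sigma=0$.

Extend $Z_\pm$ to odd functions of $\sigma$ and use interior estimates for the heat equation. This gives
$$Z_-Z_+=\sigma_-\sigma_+\big(c_0+c_1\eta+c_2\eta^2+c_3\sigma_-^2+c_4\sigma_+^2\big)+O\big((r_*/r)^{5/2}M_-M_+\big).$$
The coefficients depend only on $w_0$ and the barriers. By Step 3, the polynomial contributes negligibly.

If no such number exists, we simply bound $Z_-Z_+$ by $M_-M_+$. In either case, the $x$-th term is at most
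$$C\,[\,|d_x|\,]\;\mathbb E\int dw_0\,(r_*/r)^{5/2}M_-M_+, \tag{5.4}$$
up to a negligible error. The integral is restricted to those $w_0$ with $\beta(x)\le w_0+C\sqrt{r_*}$ and $\beta'(x)\le-w_0+C\sqrt{r_*}$, since otherwise the indicator vanishes.

**Step 5. Contact with a barrier.** W.h.p. the admissible $w_0$ form an interval of length at most $G^C$, and $M_\pm\le C$. So the largest value of $r$ contributes at most $G^C\ell^{5/2}$ to the expectation in (5.4).

For smaller $r$, one of the barriers comes close to the corresponding path. Say it is $\beta$. By Hölder continuity, w.h.p. $|w_0-\beta^{(i)}(x)|\le CG\sqrt r$ for some $i$. This confines $w_0$ to a set of measure $CG\sqrt r$.

Let $\Delta$ denote increments from the point $x+2r$. Up to a negligible error, $M_+\le Cp_+$, where $p_+$ is the conditional probability that
$$\Delta\beta^{(i)}-CG\sqrt r\le\Delta f'\le-\Delta g+CG\sqrt r\qquad\text{on }[x+2r,x+4r_1].$$
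Define $p_-$ in the same way. The second inequality alone gives $p_\pm\le G^Cr^{1/2}$.

Three independent Brownian motions with initial gaps of order $z$ stay ordered for time $y$ with probability at most $C(z/\sqrt y)^3$, by the Karlin–McGregor formula. On an interval of length $4r_1$, the drifts can be removed with a density whose moments are bounded.

With (L3) and Hölder's inequality, this gives $\mathbb Ep_\pm\le G^Cr^{3/2}$. By Cauchy–Schwarz,
$$\mathbb E[p_-p_+]\le G^Cr^2 .$$
Each dyadic $r$ therefore contributes at most $G^C(r_*/r)^{5/2}\,r^{1/2}\,r^2\le G^C\ell^{5/2}$ to the expectation in (5.4).

There are $O(\log(1/s))$ values of $r$ and at most $G^C/\ell$ values of $x$. By (5.3), the sum (5.2) is at most
$$G^C\,\ell^{-1}\cdot\ell^{1/2}s^{-\omega}\cdot\ell^{5/2}=G^Cs^{4/3-\omega}.$$
For small $\varepsilon$ this is at most $Cs^{5/4}$. ∎

## 6. Appendix: Proof of Lemmas 4.1 and 5.2

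*Proof of Lemma 4.1.* (a) A short-time version is [D, Proposition 2.6]. Exponential last passage percolation converges to $\mathcal L$ together with its geodesics [DV].

In the lattice model, let the $i$-th copy share the weights above $O_i$ and have fresh weights elsewhere. Take a joint subsequential limit.

For a continuous path in $O_i$ and a sufficiently fine partition, the geodesics between consecutive points stay inside $O_i$ in both limiting landscapes. The corresponding prelimit passage times then agree, and so do the limits. Path length is the limit of these partition sums.

(b) We have $f_n:=h_n\diamond\mathcal L_{r/2}\to f:=h\diamond\mathcal L_{r/2}$ locally uniformly. Restricting $f_n$ and $f$ to a large interval changes their further evolution on a given compact set only with small probability.

After conditioning, translating and scaling, we may therefore assume that $f_n\to f$ uniformly on $[1,x_0]$. We must compare $f_n\diamond\mathcal L_1$ with $f\diamond\mathcal L_1$ on $[1,y_0]$.

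Let $\mathcal A$ be the parabolic Airy line ensemble, and let $\mathcal A[\,\cdot\to\cdot\,]$ denote last passage values across it. By [SV, Lemmas 3.9 and 3.10], outside an event whose probability vanishes as $N\to\infty$,
$$(f\diamond\mathcal L_1)(y)=H_1^f(y),\qquad H_i^f(y)=\max_{i\le j\le N}\big(g_j(f)+\mathcal A[(0,j)\to(y,i)]\big).$$
The exceptional event does not depend on $f$. The numbers $g_j(f)$ are $1$-Lipschitz in $f$ and are determined by $\mathcal A$ on $(-\infty,0]$.

Condition on that part of $\mathcal A$. By [CH], the increments of the top $N$ lines on $[0,y_0]$ are absolutely continuous with respect to independent Brownian motions. The $H_i^f$ are these lines, each reflected off the next. They are almost surely distinct at $y=1/2$.

Add to the $i$-th line the adapted ramp
$$(H_i^f-H_i^{f_n})(1/2)\cdot\min\big((y-1/2)_+/\eta,\ 1\big).$$
If no collision occurs on $[1/2,1/2+\eta]$, the shifted system for $f_n$ coincides afterwards with the original system for $f$.

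For fixed $\eta$, the shift changes Wiener measure by $o(1)$ in total variation as $n\to\infty$, by Girsanov's theorem. The same holds for any absolutely continuous law, by approximating its density in $L^1$ with bounded continuous functions. Let $n\to\infty$, then $\eta\to0$, then $N\to\infty$. ∎

*Proof of Lemma 5.2.* TASEP in Bernoulli$(1/2)$ equilibrium, run backward in time, is TASEP with reversed jumps. Pass to the limit using [MQR, NQR].

Let $\mathsf W$ be two-sided Wiener measure with Lebesgue height. We find that $(h,f,f')$ with $h\sim\mathsf W$ has the same law as $(h^*,f^*,f')$ with $f'\sim\mathsf W$.

Let $\nu_R$ have the drift of $\nu$ on $[-R,R]$ and no drift elsewhere. Its density with respect to $\mathsf W$ is a constant times $\exp(h(0)-h(R)/2-h(-R)/2)$. With $\xi=h^*-f'$, we obtain
$$\int\nu_R(dh)\,\mathbb E\Psi(h,f,f')=\int\nu_R(df')\,\mathbb E\big[e^{\xi(0)-\xi(R)/2-\xi(-R)/2}\,\Psi(h^*,f^*,f')\big].$$

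Take $\Psi$ bounded, local, and supported on bounded heights. By (L1), the variables $\xi(0)$ and $\xi(\pm R)$ have all exponential moments, uniformly in $R$.

As $R\to\infty$, the variables $\xi(\pm R)$ converge in law. By Lemma 4.1(a) and the independence of Brownian increments, they become independent of the remaining variables. This gives the identity, with $C=\lim_R\mathbb Ee^{-\xi(R)/2-\xi(-R)/2}$. A monotone class argument extends it to all $\Psi\ge0$. ∎
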